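\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[Close conjugate algebraic numbers]{Close conjugate algebraic numbers: the range of the random polynomial law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Conjugate algebraic numbers, root separation, correlation functions, small derivative at a root, Hankel matrices, Hausdorff dimension}
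\subjclass[2020]{Primary, 11N45; secondary, 11C08, 11J83, 11H06}

\begin{document}

\begin{abstract}
We count pairs of real conjugate algebraic numbers of degree $n\ge3$ and height at most $Q$ at distance at most $Q^{-\mu}$. For $0<\mu<(n+1)/4$ we show that their number is asymptotic to $c\,Q^{n+1-2\mu}$, where $c$ comes from the correlation function of the zeros of a random polynomial. More generally, the limit law of G\"otze, Koleda and Zaporozhets for tuples of conjugates holds at these scales near the real diagonal, with a power saving. Their error term covers only $\mu<1/2$.

The range is asymptotically optimal: for $n/4+\sqrt n\le\mu<n/2-1$ the number of pairs exceeds the prediction by a power of $Q$. Hence the lower bound of Beresnevich, Bernik and G\"otze, which holds for $\mu\le(n+1)/3$, is sharp below $(n+1)/4$ but, for large $n$, not in its whole range. We also obtain the sharp upper bound for the number of minimal polynomials with small derivative at a root in the range $\mu<(n+1)/4$, and we show that the Hausdorff dimension conjecture of the same three authors fails even for irreducible polynomials.
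\end{abstract}

\maketitle

\section{Introduction}
How many algebraic numbers of degree $n$ have a conjugate very close to them? G\"otze, Koleda and Zaporozhets~\cite{GKZ} proved that, on any fixed set, the conjugate algebraic numbers of height at most $Q$ are distributed as $Q\to\infty$ like the zeros of a random polynomial. Such zeros repel each other linearly. The model therefore predicts about $Q^{n+1}\delta^2$ pairs of real conjugates at distance at most $\delta$.

In Diophantine approximation one needs this information for $\delta=Q^{-\mu}$ with $\mu$ comparable to $n$. At such scales a comparison of integer points with volume breaks down. The polynomials in question fill a layer around the discriminant hypersurface, which for $\mu>1/2$ is thinner than the spacing of the lattice. For $\mu>1$ the polynomials with an exact double root already outnumber the prediction, so irreducibility has to be used in an essential way.

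We prove that the prediction is correct for $\mu<(n+1)/4$ and that it is false at $\mu=n/4+\sqrt n$ for large $n$. Thus the random polynomial law for close real conjugates is valid up to the exponent $n/4+O(\sqrt n)$ and then breaks down. In all asymptotic statements $n\ge3$ is \emph{fixed} and $Q$ grows.

Notation is collected in Section~\ref{s-def}. The asymptotic formula is stated in Section~\ref{s-main}, and its failure in Section~\ref{s-fail}. Section~\ref{s-der} deals with small derivatives and Hausdorff dimension. The proofs occupy Sections~\ref{s-pf}--\ref{s-pfdim}.

\section{Basic definitions}\label{s-def}
Let $V_m$ be the space of real polynomials of degree at most $m$, and let $\Lambda_m\subset V_m$ be the lattice of integer polynomials. Put $V:=V_n$ and $\Lambda:=\Lambda_n$. We write $H(F)$ for the largest modulus of a coefficient of $F$, and $F_i(x):=F^{(i)}(x)/i!$. In bounded degree $H(FG)\asymp H(F)H(G)$, and $H$ is comparable to the Mahler measure.

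Fix $p\in(0,\infty]$ and positive weights $w_0,\dots,w_n$. For $P=\sum a_iX^i\in V$ let $h[P]$ be the $l_p$-norm of $(w_0a_0,\dots,w_na_n)$, and let $\mathbb B:=\{P\in V:h[P]\le1\}$.

\emph{Irreducible} means irreducible over $\mathbb Q$. An integer polynomial is \emph{prime} if it is irreducible and primitive and has positive leading coefficient. The height of an algebraic number is the value of $h$ at its prime polynomial.

Let $0<k+2l\le n$ and $B\subset\R^k\times\C_+^l$. Denote by $N_P(B)$ the number of ordered tuples $(\bx,\bz)=(x_1,\dots,x_k,z_1,\dots,z_l)\in B$ of distinct zeros of $P$, and put
\[
\Phi(Q,B):=\sum_{\substack{P\text{ prime},\ \deg P=n\\ h[P]\le Q}}N_P(B).
\]
Let $\rho_{k,l}$ be the mixed $(k,l)$-correlation function of the zeros of $\sum_{i=0}^n\eta_iX^i/w_i$. Here the $\eta_i$ are independent, with density proportional to $e^{-|t|^p}$ (uniform on $[-1,1]$ if $p=\infty$). The only property of it that we need is the identity
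\begin{equation}\label{e-vol}
\int_{\mathbb B}N_P(B)\,\dd P=\Vol(\mathbb B)\int_B\rho_{k,l}(\bx,\bz)\,\dd\bx\,\dd\bz,
\end{equation}
proved in~\cite[Section~6.2]{GKZ}.

\section{Distribution of close conjugates}\label{s-main}
We consider sets which shrink to the real diagonal.

\begin{definition}
A set $B\subset\R^k\times\C_+^l$ is \emph{$\delta$-thin} if either $k\ge2$ and $|x_1-x_2|\le\delta$ on $B$, or $l\ge1$ and $\operatorname{Im}z_1\le\delta$ on $B$.
\end{definition}

By the complexity of a semialgebraic set we mean a bound for the number and the degrees of the polynomials defining it. Their coefficients are arbitrary, so the set $B$ below may depend on $Q$.

\begin{theorem}\label{t-main}
Let $n\ge3$ and $0<\mu<(n+1)/4$. There is $\eta=\eta(n,\mu)>0$ such that for $Q\ge1$, $Q^{-\mu}\le\delta\le1$ and every $\delta$-thin semialgebraic set $B$,
\[
\Phi(Q,B)=\frac{\Vol(\mathbb B)}{2\zeta(n+1)}\,Q^{n+1}\int_B\rho_{k,l}(\bx,\bz)\,\dd\bx\,\dd\bz+O\bigl(Q^{n+1-\eta}\delta^2\bigr).
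\]
The implied constant depends only on $n$, $\mu$, $h$ and the complexity of $B$.
\end{theorem}

Let $\Phi_2(Q,\delta)$ be the number of pairs of real conjugates $\alpha<\alpha'\le\alpha+\delta$ of degree $n$ and height at most $Q$.

\begin{corollary}\label{c-pairs}
If $0<\mu<(n+1)/4$, then $\Phi_2(Q,Q^{-\mu})\sim c\,Q^{n+1-2\mu}$, where
\[
c=\frac1{4\zeta(n+1)}\int_\R\ \int_{T\in V_{n-2}:\ h[(X-x)^2T]\le1}T(x)^2\,\dd T\,\dd x .
\]
\end{corollary}
\begin{proof}
The Jacobian of $(x_1,x_2,T)\mapsto(X-x_1)(X-x_2)T$ has absolute value $|x_1-x_2|\,|T(x_1)T(x_2)|$. For $|x_1-x_2|\le1$, the integral of $|T(x_1)T(x_2)|$ over those $T$ for which the product lies in $\mathbb B$ is $O((1+|x_1|)^{-6})$. Apply Theorem~\ref{t-main}, \eqref{e-vol} and dominated convergence.
\end{proof}

By Mahler's inequality~\cite{Mah}, conjugates of height at most $Q$ are $\gg Q^{1-n}$ apart. Beresnevich, Bernik and G\"otze~\cite[Corollary~1]{BBG} proved that
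\begin{equation}\label{e-BBG}
\Phi_2(Q,Q^{-\mu})\gg Q^{n+1-2\mu}\qquad\text{for }0<\mu\le(n+1)/3 .
\end{equation}
The error term $O(Q^n)$ of~\cite{GKZ} yields an asymptotic formula, on bounded sets, for $\mu<1/2$. Root separation at a fixed scale was studied in~\cite{GZ}. For cubic polynomials there are precise results on the related problem of small discriminants, see~\cite{KGK,Bad}.

Theorem~\ref{t-main} does not treat two close non-real conjugates lying far from the real axis.

\section{Failure of the random polynomial law}\label{s-fail}
The volume prediction ceases to be correct well before the end of the range in~\eqref{e-BBG}.

\begin{theorem}\label{t-fail}
Let $m=\lfloor n/2\rfloor$, let $j$ be an integer with $m<j<2m$, and put
\[
\theta_j:=n+1-j+\frac{(j-m)^2-(n+1-2m)j-m+1}{2m}.
\]
For every interval $J\subset\R$ and all large $Q$ there are $\gg_JQ^{\theta_j}$ pairs of conjugates in $J$, of degree $n$ and height at most $Q$, at distance $\asymp_JQ^{-j/2}$. In particular,
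\begin{equation}\label{e-fail}
\Phi_2(Q,Q^{-\mu})\gg Q^{n+1-2\mu+1/2}\qquad\text{for }\ \frac n4+\sqrt n\le\mu<\frac n2-1 .
\end{equation}
\end{theorem}

The ranges in~\eqref{e-BBG} and~\eqref{e-fail} overlap for $n\ge136$. The first assertion, with $j=26$, shows that~\eqref{e-BBG} is not sharp already for $n=38$ and $\mu=13$. We do not decide what happens for $(n+1)/4\le\mu<n/4+\sqrt n$, apart from what the first assertion gives.

The polynomials used are $A^2+(qX-b)^jT$. They are a many-parameter version of the examples of Mignotte~\cite{Mig} and of Bugeaud and Mignotte~\cite{BM}. The new point is that such examples can outnumber the prediction.

\section{Small derivatives and Hausdorff dimension}\label{s-der}
The proof of Theorem~\ref{t-main} also gives the following bound.

\begin{theorem}\label{t-der}
Let $n\ge3$ and $0\le v\le\mu<(n+1)/4$. The number of irreducible integer polynomials $P$ of degree $n$ with $H(P)\le Q$ such that
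\[
|P(x)|\le Q^{1-2v},\qquad|P'(x)|\le Q^{1-v}\qquad\text{for some }x\in[-2,2]
\]
is $O_{n,\mu}(Q^{n+1-2v})$.
\end{theorem}

In particular this bounds the number of minimal polynomials with $|P'(\alpha)|\le Q^{1-v}$ at a root $\alpha\in[-2,2]$, and the exponent is sharp by~\eqref{e-BBG}. This counting problem goes back to R.~C.~Baker~\cite{rB}. The earlier bounds known to us, for $|\alpha|<1/2$, are $Q^{n+1-v}$ for $v\le3/2$ in~\cite{BVK}, $Q^{n+1-v/7}$ for $1.4\le v\le7(n+1)/16$ in~\cite{KV}, and $Q^{n+1-3v/5}$ for $3/2\le v\le(n+1)/2$ in~\cite{VK}.

Now consider the points $x\in[-\frac12,\frac12]$ for which the system
\begin{equation}\label{e-sys}
|P(x)|<H(P)^{-\omega-\mu},\qquad|P'(x)|<H(P)^{1-\mu}
\end{equation}
has infinitely many solutions $P\in\Lambda$. Conjecture~1 of~\cite{BBG} states that they form a set of Hausdorff dimension $(n+1-2\mu)/(\omega+1)$ whenever $0<\mu<(n+1)/3$ and $\omega>n-2\mu$. For $\mu=0$ this formula is the theorem of Baker and Schmidt~\cite{BS} and Bernik~\cite{Ber}.

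For $\mu>\lceil n/2\rceil/2$ and large $\omega$, squares of polynomials already give a larger set, by~\cite{BS}. So the real question concerns irreducible solutions. Let $\mathcal E(\mu,\omega)$ be the set obtained by allowing only prime polynomials of degree $n$ in~\eqref{e-sys}.

\begin{corollary}\label{c-dim}
Let $\omega$ be sufficiently large in terms of $n$ and $\mu$. Then
\begin{align*}
\dim\mathcal E(\mu,\omega)&\le\frac{n+1-2\mu}{\omega+1}&&\text{if }\ 0<\mu<\frac{n+1}4,\\
\dim\mathcal E(\mu,\omega)&\ge\frac{n+1-2\mu+1/2}{\omega+1}&&\text{if }\ \frac n4+\sqrt n\le\mu<\frac n2-1 .
\end{align*}
In particular, for $n\ge136$ the conjecture fails even for irreducible polynomials.
\end{corollary}

\section{Proof of Theorems \ref{t-main} and \ref{t-der}}\label{s-pf}
In this section and the next,
\[
\nu:=n+1,\qquad N:=n+2,\qquad I:=[-2,2],
\]
$\mu\in(0,\nu/4)$ is fixed, and $Q$ is large. For $0<u\le1$, the \emph{$u$-partition} is a fixed partition of $I$ into intervals with lengths between $u/2$ and $u$.

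\subsection{Methods of Proof: Integer Points in Thin Boxes}
For $x\in I$ and $0<u\le\kappa\le1$ put
\[
t_0:=\kappa u^2,\qquad t_1:=\kappa u,\qquad t_2:=\kappa,\qquad t_i:=1\quad(i\ge3),
\]
and define the box
\[
K(x;\kappa,u):=\{F\in V:\ |F_i(x)|\le Qt_i\text{ for }0\le i\le n\}.
\]
A typical element has two zeros at distance about $u$ from $x$ and a third at distance about $\kappa$. The volume of the box is $\asymp Q^\nu(\kappa u)^3$. By Taylor's formula,
\begin{equation}\label{e-move}
K(x';\kappa,u)\subset O(1)\,K(x;\kappa,u)\qquad\text{if }|x-x'|\le u .
\end{equation}

For a box $K$ let $\cN(K):=\#(\Lambda\cap K)$, and let $\lambda(K)$ be the last successive minimum of $K$ with respect to $\Lambda$. The dual lattice $\Lambda^*$ consists of the linear forms $y$ on $V$ which are integral on $\Lambda$. We put $\|y\|:=\max_{F\in K}|y(F)|$.

\begin{lemma}\label{l-geo}
{\rm(a)} For fixed $C$ we have
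\[
\cN(CK)\ll\cN(K)\ll\Vol(K)\,\#\{y\in\Lambda^*:\|y\|\le1\}.
\]
If $\lambda(K)\le1$, then $\cN(K)\ll\Vol(K)$.

{\rm(b)} Let $E\in V$ and $M\ge1$. Suppose that $|y(E)|<1/M$ for all $y\in\Lambda^*$ with $\|y\|\le M$. Then for every real $c$ with $|c|\le M$ there is $U\in\Lambda$ with $U-cE\in O(1/M)K$.
\end{lemma}
\begin{proof}
Let $\lambda_i$ be the successive minima of $K$. By the theorems of Minkowski and Mahler~\cite[Chapter~VIII]{Cas}, $\prod\lambda_i\asymp1/\Vol(K)$, and there are dual bases $(U^{(i)})$ of $\Lambda$ and $(y^{(i)})$ of $\Lambda^*$ with $U^{(i)}\in O(\lambda_i)K$ and $\|y^{(i)}\|\ll1/\lambda_i$. Hence $\cN(CK)\asymp\prod\max(1,1/\lambda_i)$, and the number of $y$ with $\|y\|\le1$ is $\asymp\prod\max(1,\lambda_i)$. This gives (a).

For (b) we claim that $y(cE)$ is within $2\|y\|/M$ of an integer for every nonzero $y\in\Lambda^*$. This is trivial if $\|y\|>M$. Otherwise apply the hypothesis to a multiple of $y$ with norm in $[M/2,M]$, which gives $|y(E)|\le2\|y\|/M^2$. Now round the coordinates of $cE$ in the basis $(U^{(i)})$.
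\end{proof}

\begin{lemma}\label{l-nd}
There is $\eta_1=\eta_1(n)>0$ such that for $Q^{-\nu/4}\le u\le1$ the set of $x\in I$ with $\lambda(K(x;1,u))\ge Q^{-1/8}$ has measure $O(Q^{-\eta_1})$.
\end{lemma}
\begin{proof}
We use the following case of~\cite[Theorem~1.4]{BKM}. Let $0<b_0\le b_1\le T$, $T\ge1$ and $\Delta:=b_0b_1T^{n-1}\le1$. Then the set of $x\in I$ for which some nonzero $F\in\Lambda$ has $|F(x)|<b_0$, $|F'(x)|<b_1$ and $H(F)<T$ has measure $\ll\Delta^{1/(\nu(2n-1))}$.

Put $W:=Q^\nu u^3\ge Q^{\nu/4}$. For $x$ as in the lemma, Minkowski's second theorem gives a nonzero $F\in\Lambda\cap sK(x;1,u)$, where $s\asymp(Q^{1/8}/W)^{1/n}$. Take $T\asymp sQ$, $b_1=Tu$ and $b_0=Tu^2$. If $T<1$, no such $F$ exists. Otherwise the quoted result applies, with $\Delta\asymp s^\nu W\ll(Q^{\nu/8}/W)^{1/n}\le Q^{-1/8}$.
\end{proof}

Given $\delta$, call $x\in I$ \emph{regular} if $\lambda(K(x;1,\delta))\le Q^{-1/40}$. Near regular points we can count by volume. A splitting of this kind is used in~\cite{BBG} and~\cite{BY}, where only the measure of the irregular set has to be bounded. We need to bound the number of polynomials that belong to it.

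\begin{proposition}\label{p-key}
There is $\eta=\eta(n,\mu)>0$ with the following property. For fixed $C$ and $Q^{-\mu}\le\delta\le1$, the number of irreducible $P\in\Lambda$ of degree $n$ lying in $CK(x;1,\delta)$ for some irregular $x\in I$ is $O(Q^{\nu-\eta}\delta^2)$.
\end{proposition}

This is the main step. Its proof is postponed to Section~\ref{s-key}.

\subsection{Proof of Theorem~\ref{t-der}}
Put $\delta:=Q^{-v}$. Each polynomial in question lies in $O(1)K(x;1,\delta)$ for some $x\in I$. Irregular $x$ are covered by Proposition~\ref{p-key}. By~\eqref{e-move} and Lemma~\ref{l-geo}(a), the regular $x$ in one interval of the $\delta$-partition account for $O(Q^\nu\delta^3)$ polynomials. There are $O(1/\delta)$ intervals. \qed

\subsection{Proof of Theorem~\ref{t-main}}
Call $x_1$, respectively $z_1$, the marked coordinate, according to the case in the definition of a thin set. On the part of $B$ where it has modulus greater than $2$, replace $P$ by $X^nP(1/X)$, replace each coordinate $z$ by $1/\bar z$, and reverse the weights. (Tuples with a zero coordinate contribute to neither side.) This preserves thinness, bounded complexity, $\Phi$ and the integral~\eqref{e-vol}. So we may assume that the real part of the marked coordinate lies in $I$.

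Let $\Psi(Q)$ be the sum of $N_P(B)$ over all irreducible $P\in\Lambda$ of degree $n$ with $h[P]\le Q$, and let $\mathcal V$ be the quantity~\eqref{e-vol}. For an interval $J$ of the $\delta$-partition, let $B_J$ be the part of $B$ where the real part of the marked coordinate lies in $J$. For $1\le m\le n!$ put
\[
S_{J,m}:=\{P\in V\setminus\{0\}:\ h[P]\le Q,\ N_P(B_J)=m\}.
\]
An element of $S_{J,m}$ has two zeros within $O(\delta)$ of any $x\in J$. Hence $S_{J,m}\subset O(1)K(x;1,\delta)$ for all $x\in J$.

Suppose that $J$ contains a regular point $x$, and let $\lambda_1\le\dots\le\lambda_\nu\le Q^{-1/40}$ be the minima of $K=K(x;1,\delta)$. Map $K$ linearly onto the unit cube. The images of the sets $S_{J,m}$ are uniformly bounded and belong to one family definable in the o-minimal structure $\R_{\exp}$. For such a family, the theorem of Barroero and Widmer~\cite[Theorem~1.3]{BW} gives
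\[
\bigl|\#(\Lambda\cap S_{J,m})-\Vol(S_{J,m})\bigr|\ll\sum_{i=0}^{n}\frac1{\lambda_1\cdots\lambda_i}\ll Q^{-1/40}\Vol(K).
\]

Next we discard the polynomials which are not irreducible of degree $n$, as in~\cite{Gal}. In the basis $(U^{(i)})$, the coordinates of the points of $S_{J,m}$ lie in a box with sides $\asymp1/\lambda_i\ge Q^{1/40}$. Modulo each prime, a proportion $\gg1$ of the classes are irreducible of degree $n$, and these classes contain no unwanted polynomial. The large sieve~\cite{Hux}, with the primes up to $Q^{1/80}$, bounds the number of unwanted polynomials by $O(\Vol(K)Q^{-1/80}\log Q)$. Summed over $J$, all these errors are $O(Q^{\nu-1/100}\delta^2)$.

The intervals without regular points contribute $O(Q^{\nu-\eta}\delta^2)$ to $\Psi(Q)$, by Proposition~\ref{p-key}. By Lemma~\ref{l-nd} there are $O(Q^{-\eta_1}/\delta)$ of them, so they contribute $O(Q^{\nu-\eta_1}\delta^2)$ to the volume. Thus, for some $\eta\in(0,1/100]$,
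\[
\Psi(Q)=Q^\nu\mathcal V+O\bigl(Q^{\nu-\eta}(\delta^2+Q^{-2\mu})\bigr).
\]
This holds for all $Q>0$: if $\delta<Q^{-\mu}$, regard $B$ as $Q^{-\mu}$-thin, and for bounded $Q$ the estimate is trivial. Finally $\Psi(Q)=2\sum_{d\ge1}\Phi(Q/d,B)$. Since $\nu-\eta-2\mu>1$, M\"obius inversion completes the proof. \qed

\section{Proof of Proposition~\ref{p-key}}\label{s-key}
We shrink the box in small steps. If suitable real constants can be approximated by integer polynomials, then adding these polynomials moves the critical value of $P$, and the count drops by the expected factor. The obstruction is a dual vector which is large on the constants. We show that, in the presence of an irreducible polynomial, such a vector forces $x$ to be close to an algebraic number of small degree and height. These vectors can then be counted.

\subsection{Preliminaries}
Let $\eps>0$ be sufficiently small in terms of $n$ and $\mu$, and put $M:=Q^{4\eps}$. The constants in the terms $O(\eps)$ depend only on $n$. Other implied constants may depend on $\eps$.

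For a box $K=K(x;\kappa,u)$ define $\tau$ by
\[
(\kappa u)^2=Q^{-\tau},\qquad\text{so that}\qquad\Vol(K)\asymp Q^{\nu-3\tau/2}.
\]
We consider only boxes with $\tau\le2\mu<\nu/2$. Put $E_i:=Qt_i(X-x)^i\in K$.

\begin{definition}
Fix a constant $C_0$. For given $\kappa$ and $u$, a point $x\in I$ is \emph{admissible} if $C_0K$ contains an irreducible integer polynomial of degree $n$. It is \emph{$i$-singular} ($i=0,1$) if some $y\in\Lambda^*$ has $\|y\|\le M$ and $|y(E_i)|\ge1/M$.
\end{definition}

A polynomial $A$ of degree $r$ \emph{annihilates} a linear form $y$ on $V_m$ if $y$ vanishes on $AV_{m-r}$. In this situation, for an integral form $y$, let $\iota(y,A)$ be the greatest common divisor of the $r\times r$ minors of the Hankel matrix
\[
\bigl(y(X^{i+j})\bigr),\qquad0\le i\le r-1,\quad0\le j\le m-r+1 .
\]
The idea of the next lemma is due to Davenport and Schmidt~\cite{DS}; see also~\cite{BB}.

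\begin{lemma}\label{l-ann}
Let $y\in\Lambda^*$ and $0<\|y\|\ll M$. Then $y$ has a primitive integer annihilator $A$ of least degree $r$ with the following properties. Write $H(A)=Q^a$ and $\sigma:=r+Na$. Then $1\le r\le n/2$, $a<1/2$, and
\begin{equation}\label{e-hank}
1\le\iota(y,A)\le Q^{\tau-\sigma+2ra+O(\eps)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $r$ be least such that $y$ vanishes on $AV_{n-r}$ for some nonzero $A\in\Lambda_r$, and take $A$ primitive. Counting dimensions gives $1\le r\le n/2+1$. By minimality, the $r$ rows of the Hankel matrix are independent.

Passing to the powers of $X-x$ changes the norm of the exterior product of the rows by a bounded factor. The entries then become $O(M/(Qt_{i+j}))$. Only the entries with $i+j\le2$ can have $t_{i+j}<1$. By inspection, every product of the $t_{i+j}$ over distinct rows and distinct columns is at least $t_0t_2=t_1^2=Q^{-\tau}$. So the exterior product has norm at most $Q^{\tau-r+O(\eps)}$. As it is a nonzero integer vector, $r\le\tau+O(\eps)<\nu/2$, that is, $r\le n/2$.

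The rows are integral forms on $V_{n-r+1}$ which vanish on $A\Lambda_{n-2r+1}$. This lattice is primitive by Gauss's lemma, has corank $r$, and has covolume $\asymp H(A)^{N-2r}$. Its orthogonal lattice has the same covolume. Hence the norm of the exterior product is $\asymp\iota(y,A)H(A)^{N-2r}$, which gives~\eqref{e-hank}. In particular $(N-2r)a<N/2-r$, so $a<1/2$.

It remains to see that $\deg A=r$. Otherwise $A\in\Lambda_{r-1}$, and since $n-r+1\ge3$,
\[
y(AX^{n-r+1})=y\bigl(A(X-x)^{n-r+1}\bigr)\ll MH(A)/Q=o(1).
\]
This integer then vanishes, contrary to the minimality of $r$.
\end{proof}

We record some consequences. We have $1\le\sigma<N$ and $2ra\le\sigma^2/(2N)$. Therefore
\begin{equation}\label{e-sig}
\sigma-\frac{\sigma^2}{2N}\le\sigma-2ra\le\tau+O(\eps)\le\frac{N-1}2,
\end{equation}
and so
\begin{equation}\label{e-sig2}
\sigma\le2\tau+O(\eps),\qquad\sigma\le N-\sqrt N,\qquad
\sigma\le\tfrac43\tau+O(\eps)\ \text{ if }\sigma\le N/2 .
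\end{equation}

The next lemma uses the irreducible polynomial in the box to count dual vectors.

\begin{lemma}\label{l-bez}
Let $x$ be admissible, and let $D$ be an integer polynomial of degree $r$, where $1\le r\le n/2$. The number of $y\in\Lambda^*$ with $\|y\|\ll M$ annihilated by $D$ is $O(M^rH(D)^{r-1})$.
\end{lemma}
\begin{proof}
Let $P\in C_0K$ be irreducible of degree $n$. Let $y$ act on the variable $X$, and put
\[
f_y(Z):=\sum_{i=0}^ny(X^i)Z^{-i-1},\qquad F^\#(Z):=y\Bigl(\frac{F(Z)-F(X)}{Z-X}\Bigr).
\]
For $F$ of degree $m\le n$ we have, as $Z\to\infty$,
\begin{equation}\label{e-pade}
Ff_y=F^\#+\sum_{i=0}^{n-m}y(X^iF)Z^{-i-1}+O(Z^{m-n-2}).
\end{equation}
Consider the integer polynomial
\[
W(Z):=y\Bigl(\frac{D(Z)P(X)-D(X)P(Z)}{Z-X}\Bigr)=PD^\#-DP^\# .
\]
Since $P$ is coprime to $D$ and $\deg D^\#<r$, the polynomial $W$ determines $D^\#$. By~\eqref{e-pade}, $f_y=D^\#/D+O(Z^{-n-2})$, so $W$ determines $y$. Moreover,
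\[
W=D(Pf_y-P^\#)-P(Df_y-D^\#)=y(P)D/Z+O(Z^{r-2}).
\]
Thus $\deg W\le r-1$, and the coefficient of $Z^{r-1}$ is determined by the integer $y(P)=O(M)$. It suffices to show that $H(W)\ll MH(D)$.

Write $P$ as a sum of four products $EG$, with $E\in\{E_0,\dots,E_3\}$, $G\in V_{n-3}$ and $H(G)\ll1$. For each of them,
\begin{multline*}
\frac{D(Z)E(X)G(X)-D(X)E(Z)G(Z)}{Z-X}\\
=E(X)\,\frac{D(Z)G(X)-D(X)G(Z)}{Z-X}-D(X)G(Z)\,\frac{E(Z)-E(X)}{Z-X}.
\end{multline*}
As $r\le n-2$, the form $y$ kills the last term. In the first term on the right, the coefficient of each power of $Z$ is $E(X)$ times an element of $V_{n-3}$ of height $O(H(D))$. Since the $t_i$ are nondecreasing, it lies in $O(H(D))K$. The bound follows.
\end{proof}

\begin{lemma}\label{l-norm}
Let $G$ be a prime polynomial of degree $d\le m/2$, where $m\le n$, with $H(G)\le Q$. Let $Y\ge1$. The number of nonzero integral forms $z$ on $V_m$ annihilated by $G$, with coefficients $Q^{O(1)}$ and $\iota(z,G)\le Y$, is $O(Y\log^dQ)$.
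\end{lemma}
\begin{proof}
We have $z(F)=\sum_\beta\xi_\beta F(\beta)$, where $\beta$ runs over the zeros of $G$ and $\xi_\beta=z(G/(X-\beta))/G'(\beta)$. The $\xi_\beta$ are conjugate nonzero algebraic numbers of height $Q^{O(1)}$, so $Q^{-O(1)}\le|\xi_\beta|\le Q^{O(1)}$. The Hankel matrix is the product of a Vandermonde matrix, the matrix $\operatorname{diag}(\xi_\beta)$, and another Vandermonde matrix. Hence
\[
1\le\iota(z,G)=c_G\prod_\beta|\xi_\beta|
\]
for every nonzero integral $z$ annihilated by $G$, with $c_G$ independent of $z$.

The forms to be counted lie in $O(\log^dQ)$ regions $|\xi_\beta|\le b_\beta$ with $c_G\prod b_\beta\ll Y$. In each region, cut the range of one real coordinate, or of one pair of complex conjugate coordinates, into $O(Y)$ pieces so small that the difference of two forms in one piece has $c_G\prod|\xi_\beta|<1$. Each piece then contains at most one form.
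\end{proof}

\subsection{Singular Points}
Put
\[
g(\tau):=\min\Bigl(\frac\tau9,\ \frac\nu{36},\ \frac\nu4-\frac\tau2\Bigr).
\]
The three terms give the minimum on $[0,\nu/4]$, $[\nu/4,4\nu/9]$ and $[4\nu/9,\nu/2]$, respectively.

\begin{lemma}\label{l-sing}
Let $i=0$, or let $i=1$, $\kappa=u$ and $\tau\le4\nu/9$. If $\mathcal X\subset I$ is a $u$-separated set of admissible $i$-singular points, then
\[
\sum_{x\in\mathcal X}\cN(K(x;\kappa,u))\ll Q^{\nu-\tau-g(\tau)+O(\eps)}.
\]
The set $\mathcal X$ is empty if $\tau\le1/2$.
\end{lemma}
\begin{proof}
The last assertion follows from $1\le r\le\tau+O(\eps)$ in Lemma~\ref{l-ann}.

Call $y\in\Lambda^*$ \emph{large at $x$} if $\|y\|\le2M$ and $|y(E_i)|\ge1/M$. If $y^*$ shows that $x$ is $i$-singular and $\|y\|\le1$, then one of $y\pm y^*$ is large. By Lemma~\ref{l-geo}(a), the sum is $\ll Q^{\nu-3\tau/2}\Omega$, where $\Omega$ is the number of pairs $(x,y)$ with $x\in\mathcal X$ and $y$ large at $x$. So it suffices to prove that
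\begin{equation}\label{e-Om}
\Omega\ll Q^{\max(\tau/3,\ \tau-\nu/4)+O(\eps)}.
\end{equation}
To each pair attach $A,r,a,\sigma$ by Lemma~\ref{l-ann}.

{\bf (i) The resultant.} For $\beta\in\C$ put $d_\beta:=\min(1,\max(u,|\beta-x|))$. An irreducible $P\in C_0K$ of degree $n$ satisfies
\[
|P(\beta)|\ll Q\max(1,|\beta|)^n\,d_\beta^2\max(\kappa,d_\beta).
\]
Its resultant with a nonconstant integer polynomial $F$ of smaller degree is a nonzero integer. Therefore
\begin{equation}\label{e-res}
1\ll Q^{\deg F}H(F)^n\prod_{F(\beta)=0}d_\beta^2\max(\kappa,d_\beta),
\end{equation}
where the zeros are counted with multiplicity.

{\bf (ii) The polynomial $A$ has a zero within $M^3u$ of $x$.} Suppose not. Then
\[
|A_j(x)|\ll|A(x)|(M^3u)^{-j},\qquad\prod_{A(\beta)=0}d_\beta\asymp|A(x)|/H(A).
\]

Let $i=0$. The relation $0=y(A)=\sum_jA_j(x)\,y((X-x)^j)$ gives
\[
|A(x)|\ll M^2\bigl(|A_1(x)|u+|A_2(x)|u^2+H(A)\kappa u^2\bigr).
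\]
The first two terms on the right contribute $O(|A(x)|/M)$, so $\prod d_\beta\ll M^2\kappa u^2$. Write $\kappa=u^\vartheta$ with $0\le\vartheta\le1$. Then $\max(\kappa,d_\beta)\le d_\beta^\vartheta$, and the product in~\eqref{e-res} for $F=A$ is
\[
\ll M^6u^{(2+\vartheta)^2}\le M^6u^{4+4\vartheta}=M^6Q^{-2\tau}.
\]
Hence $2\tau\le r+na+O(\eps)$. Together with~\eqref{e-sig} this gives $r+(n+4-4r)a\le O(\eps)$. The left side is linear in $a\in[0,1/2]$, and its values at the endpoints are $r\ge1$ and $n/2+2-r\ge2$. This is a contradiction.

Let $i=1$. In the same way, $y((X-x)A)=0$ gives $|A(x)|\ll M^2(|A_1(x)|u+H(A)u^2)$, so $\prod d_\beta\ll M^2u^2$. As $\kappa=u$, the product in~\eqref{e-res} is $\ll M^6u^6=M^6Q^{-3\tau/2}$. Hence $\tau\le2\sigma/3+O(\eps)$. Now~\eqref{e-sig} gives first $\sigma\ge2N/3-O(\eps)$ and then $\tau\ge4N/9-O(\eps)$. This contradicts $\tau\le4\nu/9$.

{\bf (iii) Factorization.} By (ii) we can write $A=GD$, where $G$ is prime and has a zero within $M^3u$ of $x$. Let $G,D$ have degrees $r_1,r_2$ and heights $Q^{a_1},Q^{a_2}$, and put $\sigma_j:=r_j+Na_j$. Then $\sigma=\sigma_1+\sigma_2+o(1)$. Apply~\eqref{e-res} to $G$. As $\kappa u^2\le Q^{-3\tau/4}$, we obtain, using~\eqref{e-sig2},
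\[
\sigma_1\ge\tfrac34\tau-O(\eps)\ge\tfrac38\sigma-O(\eps).
\]
In particular $\sigma_2\le2\sigma_1$, whence
\begin{equation}\label{e-split}
r_1a_1+2r_2a_2\le\frac{\sigma_1^2+2\sigma_2^2}{4N}\le\frac{\sigma^2}{4N}+o(1).
\end{equation}

{\bf (iv) Counting.} At the cost of a factor $O(\log^2Q)$, fix $r_1,r_2$ and dyadic ranges for $H(G),H(D)$. By (ii), each $A$ occurs for $O(M^3)$ points $x\in\mathcal X$. In the rest of the proof we omit the terms $O(\eps)$ in exponents.

Suppose that $\sigma\le N/2$. There are $O(Q^{(r+1)a})$ polynomials $A$. For given $A$ and $x$ there are $O(Q^{(r-1)a})$ forms $y$, by Lemma~\ref{l-bez}. The total exponent is $2ra\le\sigma/4\le\tau/3$, by~\eqref{e-sig2}.

Suppose that $\sigma>N/2$. There are $O(Q^{(r_1+1)a_1+(r_2+1)a_2})$ pairs $(G,D)$. Fix one of them and fix $x$. The form $z(F):=y(DF)$ on $V_{n-r_2}$ is annihilated by $G$, and it is nonzero by the minimality of $r$. The rows of its Hankel matrix are the images of a basis of the primitive sublattice $D\Lambda_{r_1-1}\subset\Lambda_{r-1}$ under the map $F\mapsto y(F\,\cdot)|_{V_{n-r+1}}$. So they form part of a basis of the row lattice of the Hankel matrix of $y$, and $\iota(z,G)$ divides $\iota(y,A)$.

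By~\eqref{e-hank} and Lemma~\ref{l-norm}, there are $O(Q^{\tau-\sigma+2ra})$ possibilities for $z$. Two forms $y$ with the same $z$ differ by a form annihilated by $D$. By Lemma~\ref{l-bez}, each $z$ comes from $O(Q^{(r_2-1)a_2})$ forms $y$. (If $r_2=0$, then $a_2=0$ and $z$ determines $y$.) By~\eqref{e-split}, the total exponent is
\[
a_1+r_1a_1+2r_2a_2+\tau-\sigma+2ra\le\frac12+\tau-\Bigl(\sigma-\frac{3\sigma^2}{4N}\Bigr).
\]
The bracket is concave in $\sigma\in[N/2,N-\sqrt N]$. Its values at the endpoints are $5N/16$ and $N/4+\sqrt N/2-3/4$, both at least $(N+1)/4$. So the exponent is at most $\tau-\nu/4$, and~\eqref{e-Om} follows.
\end{proof}

\subsection{Clusters of Three Zeros}
The next lemma provides the starting point of the descent.

\begin{lemma}\label{l-trip}
Let $\kappa=u$, so that $u^4=Q^{-\tau}$. For every $u$-separated set $\mathcal X\subset I$ of admissible points,
\[
\sum_{x\in\mathcal X}\cN(K(x;u,u))\ll Q^{\nu-\tau-g(\tau)+O(\eps)}.
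\]
\end{lemma}
\begin{proof}
Let $S(\tau)$ be the supremum of these sums.

{\bf (i) The case $\tau\le\nu/4$.} Fix $x$. If $0<\|y\|\ll1$, the annihilator $A$ from Lemma~\ref{l-ann} has degree at most $\nu/3$, and $R_y:=A^\#/A=f_y+O(Z^{-n-2})$. Put $R_0:=0$. The rational function $R_{y+y'}-R_y-R_{y'}$ is $O(Z^{-n-2})$ and has a denominator of degree at most $n+1$, so it vanishes. Thus $R_y$ is additive on forms of bounded norm.

Take a maximal independent family of forms $y\in\Lambda^*$ with $\|y\|\le1$, and suppose that it is nonempty. By avoiding $O(1)$ hyperplanes, we find a combination $y^*$ of them, with bounded integer coefficients, such that every pole of every $R_y$ in the family is a pole of $R_{y^*}$ of at least the same order. By~\eqref{e-pade}, the annihilator $A$ of $y^*$ annihilates the whole family, and hence every $y\in\Lambda^*$ with $\|y\|\le1$.

By Lemma~\ref{l-bez} there are $O(Q^{ra+O(\eps)})$ such forms. By~\eqref{e-sig2} we have $\sigma\le N/2$ and
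\[
ra\le\frac{\sigma^2}{4N}\le\frac{4\tau^2}{9N}+O(\eps)\le\frac\tau9+O(\eps).
\]
Since $\#\mathcal X\ll Q^{\tau/4}$, Lemma~\ref{l-geo}(a) gives $S(\tau)\ll Q^{\nu-\tau-5\tau/36+O(\eps)}$, which is enough.

{\bf (ii) The case $\tau>\nu/4$.} Let $u'=su$ with $1\le s\le Q^\eps$, and let $\tau'$ correspond to $u'$, so that $s^4=Q^{\tau-\tau'}$. Put $K':=K(x;u',u')\supset K$. Points admissible for $u$ are admissible for $u'$.

If $x$ is not $0$-singular for $K$, Lemma~\ref{l-geo}(b) gives lattice points within $O(1/M)K$ of $3c_0E_0$ for all integers $0\le c_0\le s^3$. The translates of $K$ by these points are disjoint and lie in $O(1)K'$. Hence $\cN(K)\ll s^{-3}\cN(K')$. If $x$ is not $1$-singular either, we can use the points $3c_0E_0+3c_1E_1$ with $0\le c_1\le s^2$, and we get $\cN(K)\ll s^{-5}\cN(K')$.

The set $\mathcal X$ is a union of $O(s)$ sets which are $u'$-separated. Treating the singular points by Lemma~\ref{l-sing}, we obtain
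\[
S(\tau)\ll Q^{\nu-\tau-g(\tau)+O(\eps)}+
\begin{cases}
Q^{-(\tau-\tau')}S(\tau'),&\tau\le4\nu/9,\\
Q^{-(\tau-\tau')/2}S(\tau'),&\tau>4\nu/9.
\end{cases}
\]
The function $\tau+g(\tau)$ has slope $1$ on $[\nu/4,4\nu/9]$ and slope $1/2$ beyond. Start at $\nu/4$ and make $O(1/\eps)$ steps, using $4\nu/9$ as a division point if it is reached. The lemma follows.
\end{proof}

\subsection{The Descent}
For each polynomial $P$ counted in Proposition~\ref{p-key}, choose an irregular $x=x_P$ with $P\in CK(x;1,\delta)$. Choose $\kappa\le1$ of the form $2^e\delta^{1/2}$, $e\in\Z_{\ge0}$, so that $|P_2(x)|\ll Q\kappa$ and either $e=0$ or $|P_2(x)|\ge Q\kappa$. There are $O(\log Q)$ values of $\kappa$, and we fix one. Choose
\[
\kappa=u_0>u_1>\dots>u_L=\delta/\kappa,\qquad u_{j-1}/u_j\le Q^\eps,\qquad L=O(1/\eps),
\]
where $L=0$ if $e=0$. Put $K_j(x):=K(x;\kappa,u_j)$, and let $\tau_j\le2\mu$ be the corresponding parameter. Then $P\in C_0K_L(x)\subset C_0K_j(x)$ for a fixed $C_0\ge2$. So $x_P$ is admissible at every level $j$.

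\begin{lemma}\label{l-desc}
Let $0\le i\le L$. Let $\mathcal Z$ be a subset of an interval of the $u_i$-partition, none of whose points is $0$-singular at a level $j>i$. For any $x^*\in\mathcal Z$, the number of $P$ with the given $\kappa$ and $x_P\in\mathcal Z$ is
\[
\ll(u_L/u_i)^2\,\cN(K_i(x^*))=\delta^2Q^{\tau_i}\,\cN(K_i(x^*)).
\]
\end{lemma}
\begin{proof}
For $i=L$ this follows from~\eqref{e-move}. Let $i<L$, so that $e>0$. Put $c_j:=2^{L-j}C_0$, and let $\mathcal F_j$ be the set of all $F\in\Lambda$, irreducible or not, such that
\begin{equation}\label{e-Fj}
F\in c_jK_j(x)\quad\text{and}\quad|F_2(x)|\ge Q\kappa/c_j\qquad\text{for some }x\in\mathcal Z.
\end{equation}
Our polynomials lie in $\mathcal F_L$, and $\#\mathcal F_i\ll\cN(K_i(x^*))$ by~\eqref{e-move}. It suffices to prove that
\begin{equation}\label{e-step}
(u_{j-1}/u_j)^2\,\#\mathcal F_j\ll\#\mathcal F_{j-1}\qquad(i<j\le L).
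\end{equation}

Let $J$ be an interval of the $u_j$-partition which meets $\mathcal Z$, and let $m$ be an integer with $0\le m\le(u_{j-1}/u_j)^2$. By Lemma~\ref{l-geo}(b) and~\eqref{e-move}, there is $U_{J,m}\in\Lambda$ with
\[
U_{J,m}-mQ\kappa u_j^2\in O(1/M)K_j(x)\qquad\text{for all }x\in J.
\]
For $F\in\mathcal F_j$ choose $x$ as in~\eqref{e-Fj}, let $J$ contain $x$, and put $F^*:=F+U_{J,m}$. Then $F^*\in\mathcal F_{j-1}$, with the same point $x$.

We claim that the map $(F,m)\mapsto F^*$ has fibres of bounded size. Indeed,
\[
|F^*_2(x)|\gg Q\kappa,\qquad|F^*_1(x)|\ll Q\kappa u_j,\qquad F^*(x)=(m+O(1))Q\kappa u_j^2 .
\]
For a given $F^*$, the first two inequalities confine $x$ to $O(1)$ intervals of length $O(u_j)$. On each of them $F^*$ varies by $O(Q\kappa u_j^2)$. So there are $O(1)$ possibilities for $J$ and $m$, and hence for $F$. This proves~\eqref{e-step}.
\end{proof}

We can now finish the proof. To each $P$ we shall assign a level $i$ such that $x_P$ is not $0$-singular at any later level. For a fixed $i$, we group the points $x_P$ by the intervals of the $u_i$-partition and choose a representative $x^*$ in each group. The representatives form $O(1)$ sets which are $u_i$-separated. By Lemma~\ref{l-desc}, the number of polynomials concerned is
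\begin{equation}\label{e-fin}
\ll\delta^2Q^{\tau_i}\sum_{x^*}\cN(K_i(x^*)).
\end{equation}
Put $\eta_2:=\min(1/90,\ \nu/4-\mu)$, so that $g(\tau)\ge\eta_2$ for $1/10\le\tau\le2\mu$.

{\bf (i) The case $\kappa\le Q^{-1/40}$.} Let $i$ be the last level at which $x_P$ is $0$-singular, or $i=0$ if there is none. Here $\tau_i\ge\tau_0\ge1/10$. By Lemma~\ref{l-sing} if $i>0$, and by Lemma~\ref{l-trip} if $i=0$, the quantity~\eqref{e-fin} is $\ll Q^{\nu-\eta_2+O(\eps)}\delta^2$.

{\bf (ii) The case $\kappa>Q^{-1/40}$.} Call a level $j$ \emph{fine} for $x$ if $\lambda(K_j(x))\le Q^{-1/20}$. Level $0$ is fine, since $\lambda(K_0(x))\ll1/(Q\kappa^3)$. Level $L$ is not fine for $x_P$, since $K_L(x)\subset\kappa^{-1}K(x;1,\delta)$ and $x_P$ is irregular. Let $i$ be the last level which is fine or $0$-singular for $x_P$. We treat the two alternatives separately.

If $x_P$ is $0$-singular at level $i$, then $\tau_i>1/2$, and Lemma~\ref{l-sing} gives the same bound as in (i).

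Otherwise level $i$ is fine, $i<L$, and level $i+1$ is not fine. As $K_i\subset Q^{2\eps}K_{i+1}$, we have $\lambda(K_i(x_P))>Q^{-1/20-2\eps}$. For every $x'$ in the same interval of the $u_i$-partition, $K(x';1,u_i)\subset O(1/\kappa)K_i(x_P)$, and so $\lambda(K(x';1,u_i))\ge Q^{-1/8}$. By Lemma~\ref{l-nd} there are $O(Q^{-\eta_1}/u_i)$ such intervals. Each has $\cN(K_i(x^*))\ll Q^\nu(\kappa u_i)^3$, by Lemma~\ref{l-geo}(a). Thus~\eqref{e-fin} is $\ll Q^{\nu-\eta_1}\delta^2$.

Summing over $i$ and $\kappa$, with $\eps$ small enough, we obtain Proposition~\ref{p-key} with $\eta=\frac12\min(\eta_1,\eta_2)$. \qed

\section{Proof of Theorem~\ref{t-fail}}\label{s-pffail}
We may assume that $J$ is bounded. Implied constants may depend on $J$. Note that $m\ge2$ and $j\ge3$. Take an odd prime $q\asymp Q^{1/(2m)}$ and a reduced fraction $b/q$ in the middle third of $J$. There are $\asymp q$ such fractions. Put $\ell:=qX-b$.

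Since $\gcd(b,q)=1$, there is $A^\circ\in\Lambda_m$ with $A^\circ(b/q)=q^{-m}$. Write $A^\circ=q^{-m}+\ell R$ with $R\in V_{m-1}$. Reducing the coefficients of $R$ modulo $1$, we may assume that $H(A^\circ)\ll q$. Consider all polynomials
\[
P=A^2+\ell^jT,\qquad A=A^\circ+\ell S,
\]
where $S\in\Lambda_{m-1}$ and $T\in\Lambda_{n-j}$ satisfy
\begin{align*}
H(S)&\le Q^{1/2}/q,& S(b/q)&\ge Q^{1/2}/(2q),& A&\equiv1\pmod2,\\
H(T)&\le Q/q^j,& (-1)^{j+1}T(b/q)&\ge Q/(2q^j),& T&\equiv2X^{n-j}\pmod4 .
\end{align*}
Since $q$ is odd, $A^\circ-1$ is divisible by $\ell$ modulo $2$, so the congruence for $A$ prescribes one class of $S$ modulo $2$. Both $Q^{1/2}/q$ and $Q/q^j$ tend to infinity. Hence the number of triples $(b,S,T)$ is
\[
\asymp q\,(Q^{1/2}/q)^m\,(Q/q^j)^{n-j+1}\asymp Q^{\theta_j}.
\]
We have $H(P)\ll Q$ and $P\equiv1+2X^{n-j}\ell^j\pmod4$. So $P$ has degree $n$, and $X^nP(1/X)$ satisfies Eisenstein's criterion at $2$. Thus $P$ is irreducible.

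We have $A(b/q)\asymp Q^{-1/2}$, and $A'\asymp Q^{1/2}$ is positive within $O(1/Q)$ of $b/q$. So $A$ has a zero $\beta<b/q$ with $b/q-\beta\asymp1/Q$. For $|x-\beta|=o(1/Q)$,
\[
A(x)^2\asymp Q(x-\beta)^2,\qquad-\ell(x)^jT(x)\asymp Q^{1-j},
\]
the second quantity being positive. As $j\ge3$, it follows that $P$ has a real zero on each side of $\beta$, at distance $\asymp Q^{-j/2}$ from it.

Different triples give different pairs of zeros. Indeed, the pair lies within $O(1/Q)$ of $b/q$, so it determines $b$. It then determines $P$, because $P$ is irreducible and $P(b/q)=q^{-2m}$. If $A^2\equiv\tilde A^2\pmod{\ell^j}$, then $\ell^j$ divides $A-\tilde A$, since $(A+\tilde A)(b/q)\ne0$. As $j>m$, we get $A=\tilde A$. So $P$ determines $S$ and $T$. Passing to primitive parts and replacing $Q$ by a small constant multiple of it proves the first assertion.

For~\eqref{e-fail} take $j:=\lfloor2\mu\rfloor+1$. Then $j>2\mu$, $j\le n-2<2m$ and $j-m>2\sqrt n$. Therefore
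\begin{equation}\label{e-theta}
\theta_j\ge n+1-j+\frac{(j-m)^2}{2m}-\frac52\ge n+1-j+\frac32\ge n+1-2\mu+\frac12,
\end{equation}
and the theorem follows. \qed

\section{Proof of Corollary~\ref{c-dim}}\label{s-pfdim}
We first prove the upper bound. Let a prime $P$ of degree $n$ and large height $H$ satisfy~\eqref{e-sys}, and let $\alpha$ be its zero nearest to $x$. Then $|x-\alpha|\,|P'(\alpha)|\le2^{n-1}|P(x)|$. Write $|P'(\alpha)|=H^{1-v}$. By Mahler's separation bound, $v\le n^2$. Thus
\[
|x-\alpha|\ll H^{-(\omega+1+\mu-v)}.
\]
For large $\omega$, the separation bound forces $\alpha$ to be real, and~\eqref{e-sys} gives $v\ge\mu-o(1)$.

Fix $\mu_1\in(\mu,\nu/4)$. By Theorem~\ref{t-der}, each dyadic range of $H$ and $|P'(\alpha)|$ contains at most $H^{\nu-2\min(v,\mu_1)+o(1)}$ such zeros. The natural covering gives
\[
\dim\mathcal E(\mu,\omega)\le\max_{\mu\le v\le n^2}\frac{\nu-2\min(v,\mu_1)}{\omega+1+\mu-v}.
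\]
For large $\omega$ the maximum is attained at $v=\mu$.

For the lower bound take $j=\lfloor2\mu\rfloor+1$. Given an interval $J$ and a large $Q$, Section~\ref{s-pffail} provides $\asymp_JQ^{\theta_j}$ numbers $\alpha\in J$, one from each pair. They form $\asymp q|J|$ clusters of diameter $O(1/Q)$ at the fractions $b/q$, and we keep the same number of points in each cluster. By Liouville's inequality they are $\gg Q^{-2n}$ apart.

Replace $J$ by the intervals of length $Q^{-\omega-1}$ centred at these numbers. On such an interval, the prime polynomial of $\alpha$ satisfies $|P'|\ll Q^{1-j/2}$ and $|P|\ll Q^{-\omega-j/2}$. As $j/2>\mu>1$ and $H(P)\ll Q$, it satisfies~\eqref{e-sys}. Start from $[-\frac12,\frac12]$ and iterate, with a sufficiently fast growing sequence of values of $Q$. We obtain a Cantor subset of $\mathcal E(\mu,\omega)$. Divide the mass of each interval equally among its successors.

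Let $s<\theta_j/(\omega+1)$. For large $\omega$ we have $s<1/(4mn)$. Consider a subinterval of $J$ of length $t\ge Q^{-\omega-1}$. Its share of the mass of $J$ is $O(t/|J|)$ if $t\ge1/q$, is $O_J(1/q)$ if $Q^{-2n}\le t<1/q$, and is $O_J(Q^{-\theta_j})$ if $t<Q^{-2n}$. In the last two cases its mass is at most $t^s$ once $Q$ is large enough. In particular every interval $J$ of the construction has mass at most $|J|^s$, and so the mass is $O(t^s)$ in the first case too. The mass distribution principle gives $\dim\mathcal E(\mu,\omega)\ge\theta_j/(\omega+1)$, and~\eqref{e-theta} completes the proof. \qed

\end{document}
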